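\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{claim}{Claim}
\newtheorem{case}{Case}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\title{Trees and Hypertrees with Prescribed Spectral Radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Smith's theorem of 1970 determines the spectral radii of graphs up to $2$. We determine the spectral radii of trees above an absolute constant: they are exactly the totally real algebraic integers $\lambda$ whose conjugates all lie in $[-\lambda,\lambda]$. The tree can be chosen with the least possible maximum degree. We also prove that, for all but finitely many $\Delta$, the eigenvalues of trees of maximum degree at most $\Delta$ are exactly the totally real algebraic integers whose conjugates all lie in $(-2\sqrt{\Delta-1},2\sqrt{\Delta-1})$. This is a converse to the Heilmann--Lieb theorem. The first result extends to totally positive values of $(\rho/(r-1)!)^r$ for $r$-uniform hypertrees.
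\end{abstract}

\section{Introduction}
Which real numbers occur as the spectral radius $\rho(G)$ of a finite graph $G$? Smith \cite{smith} settled this for $\rho\le 2$, where the connected graphs are the simply laced Dynkin diagrams and their extensions. Hoffman \cite{hoffman} and Shearer \cite{shearer} found all limit points of spectral radii; in particular, the spectral radii of trees are dense beyond $\sqrt{2+\sqrt5}$. Lu and Man \cite{LM} carried Smith's classification over to $r$-uniform hypergraphs by means of $\alpha$-normal labelings.

For the values themselves there is an arithmetic restriction. A spectral radius $\lambda$ is a totally real algebraic integer, and its conjugates, being eigenvalues too, lie in $[-\lambda,\lambda]$. We call such a number \emph{dominant}. Not every dominant number is a spectral radius \cite[Remark 6.2]{schildkraut}. Ding, Ge and Liu decided the question for quadratic integers and for numbers at most $2$. Dong and Zhang gave a recursive criterion for trees, which Dong extended to graphs, with no bound on the length of the search; see \cite{dong} for these results. For nonnegative integer matrices that need not be symmetric, the answer is Lind's theorem \cite{lind}. The question for graphs also governs the growth of the number of equiangular lines with a fixed angle \cite{JTYZZ}.

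More is known if $\lambda$ only has to be some eigenvalue. Estes \cite{estes} proved Hoffman's conjecture that every totally real algebraic integer is an eigenvalue of a graph, and Salez \cite{salez} proved that a tree suffices. Salez's construction attaches arbitrarily many branches to one vertex, so it controls neither the degrees nor the spectral radius. If the degrees are at most $\Delta$, then all eigenvalues of a tree lie in $(-2\sqrt{\Delta-1},2\sqrt{\Delta-1})$. Heilmann and Lieb \cite{HL} proved the corresponding bound for the roots of matching polynomials.

We show that, above an absolute constant $\lambda_0$, these restrictions are the only ones.
\begin{itemize}
\item Every dominant $\lambda\ge\lambda_0$ is the spectral radius of a tree (Theorem \ref{t:radius}). So every graph with spectral radius at least $\lambda_0$ has the same spectral radius as some tree.
\item If $2\sqrt{\Delta-1}>\lambda_0$, then every totally real algebraic integer with all conjugates in $(-2\sqrt{\Delta-1},2\sqrt{\Delta-1})$ is an eigenvalue of a tree of maximum degree at most $\Delta$ (Theorem \ref{t:degree}). The same statement for $\Delta=2$ is Kronecker's classical theorem.
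\end{itemize}
Both follow from Theorem \ref{t:main}, which prescribes the spectral radius and finitely many other eigenvalues at once, with the optimal maximum degree. The constant $\lambda_0$ does not depend on the algebraic degree of the numbers involved. It is effective but very large, and small values of $\Delta\ge3$ remain open.

Our main step takes place in $\Q(x)$. We prove that every quotient of integer polynomials close enough to a quotient of consecutive Chebyshev polynomials is the Green function of a tree of bounded degree. Substituting an algebraic integer for $x$ then produces all points of the number field in an open set. This turns an exact equation into an approximation problem. Perturbing Chebyshev polynomials to obtain integer polynomials goes back to Robinson \cite{robinson}. The function $f_T$ below is taken from Salez \cite{salez}, and the greedy procedure of Lemma \ref{l:tune} is in the spirit of Shearer \cite{shearer}.

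Section 2 contains the notation and three lemmas. Section 3 constructs trees with prescribed Green function. Section 4 proves the theorems on trees, and Section 5 passes to $r$-uniform hypergraphs.

\section{Notation and Lemmas}
All trees are finite. Let $T$ be a tree with root $o$, and let $T_1,\dots,T_b$ be the components of $T-o$, rooted at the children of $o$. Write $\phi$ for the characteristic polynomial. The \emph{Green function} of $T$ is $g_T=\phi_{T-o}/\phi_T$, and it satisfies the standard recursion
\begin{equation}\label{e:green}
\frac1{g_T(x)}=x-\sum_{i=1}^b g_{T_i}(x).
\end{equation}
Put $y=x^2$ and $f_T=1-1/(xg_T)$. Then $f_T$ is a rational function of $y$, and
\begin{equation}\label{e:f}
f_T(y)=\sum_{i=1}^b\frac1{y\,(1-f_{T_i}(y))}.
\end{equation}
In the language of \cite{LM}, $f_T(y)$ is the total weight at the root when all other conditions of a $(1/y)$-normal labeling are imposed. The empty graph has spectral radius $0$ by convention.

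\begin{lemma}\label{l:basic}
Let $T$ be a rooted tree whose root has $b$ children.
\begin{enumerate}
\item If $\nu>0$ and $f_T(\nu)=1$, then $\pm\sqrt\nu$ are eigenvalues of $T$.
\item Let $\mu>\rho(T-o)^2$. Then $f_T(\mu)\ge b/\mu$. Moreover $\rho(T)^2<\mu$ if $f_T(\mu)<1$, and $\rho(T)^2=\mu$ if $f_T(\mu)=1$.
\item If every vertex has at most $q$ children, where $q\ge1$, then $\rho(T)<2\sqrt q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Item 1 follows from $1-f_T=\phi_T/(x\phi_{T-o})$. In item 2, expanding the resolvent in powers of $1/x$ gives $g_{T_i}(\sqrt\mu)\ge1/\sqrt\mu$, whence $f_T(\mu)\ge b/\mu$. By interlacing, $\phi_T$ has at most one root in $[\sqrt\mu,\infty)$, counted with multiplicity. Since $\phi_T(\sqrt\mu)$ has the sign of $1-f_T(\mu)$, item 2 follows. For item 3, induction with \eqref{e:f} and item 2 gives $f_T(4q)<1/2$ and $\rho(T)^2<4q$.
\end{proof}

Rooting at a leaf, we see that a tree of maximum degree at most $\Delta$, where $\Delta\ge2$, has $\rho<2\sqrt{\Delta-1}$.

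Let $N$ be a large even integer, to be fixed in Section 3, and put
$$\eps=1/N,\qquad k=N^{10}.$$
Define Chebyshev polynomials by $U_{-1}=0$, $U_0=1$ and $U_{n+1}=xU_n-kU_{n-1}$. For $S=\sum_i s_iu^i\in\Z[u]$ and an integer $h\ge0$, called the \emph{height}, put
$$\langle S\rangle_h=\sum_{0\le i\le h/2}s_i\,U_{h-2i}(x).$$

\begin{definition}
A \emph{label} is an element of $u\Z[u]$. A pair $(X,Y)$ of labels is \emph{$h$-good} if there is a rooted tree $T$, with at most $2k$ children at each vertex, such that
$$g_T=\frac{\langle 1+Y\rangle_h}{\langle 1+X\rangle_{h+1}}.$$
\end{definition}

The terms of $X$ of degree above $(h+1)/2$ and those of $Y$ of degree above $h/2$ play no role here. Deleting them is called \emph{truncating} the pair at height $h$. With every pair $(X,Y)$ we associate the integer $c$ and the label $E$ defined by
\begin{equation}\label{e:cE}
Y-X=u\,(c+E).
\end{equation}

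\begin{lemma}\label{l:split}
Every pair is $0$-good. Let $h\ge1$. If $h$ is odd, let $z$ be $u^{(h-1)/2}$ times the coefficient of $u^{(h+1)/2}$ in $Y$; if $h$ is even, let $z=0$. Suppose that $1\le k+c\le 2k$ and
$$kY+E-z=Y_1+\dots+Y_{k+c},$$
where the $Y_i$ are labels and each $(Y,Y_i)$ is $(h-1)$-good. Then $(X,Y)$ is $h$-good.
\end{lemma}
\begin{proof}
At height $0$ the quotient is $1/x$, the Green function of a single vertex. For $h\ge1$, the recurrence for $U_n$ gives
$$x\langle1+Y\rangle_h=\langle1+Y\rangle_{h+1}+\langle k+kY-z\rangle_{h-1}.$$
Also $\langle Y-X\rangle_{h+1}=\langle c+E\rangle_{h-1}$. Hence
$$x\langle1+Y\rangle_h-\langle1+X\rangle_{h+1}=\sum_{i=1}^{k+c}\langle1+Y_i\rangle_{h-1}.$$
Divide by $\langle1+Y\rangle_h$, join a new root to the roots of the trees for the pairs $(Y,Y_i)$, and use \eqref{e:green}.
\end{proof}

Note that $z=0$ for a truncated pair.

\begin{definition}
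The \emph{weight} of a label $X=\sum_{i\ge1} a_iu^i$ is
$$w(X)=\sum_{i\ge1}|a_i|^{1/2}\,\eps^{2i-1}.$$
To cut $X$ into $b$ \emph{even shares} is to write it as a sum of $b$ labels, each obtained from $X/b$ by rounding every coefficient up or down.
\end{definition}

Even shares always exist, and they involve only those powers of $u$ that occur in $X$.

\begin{lemma}\label{l:weight}
Let $X,Y$ be labels and $a\in\Z$.
\begin{enumerate}
\item We have $w(X+Y)\le w(X)+w(Y)$, $w(aX)=|a|^{1/2}w(X)$, $w(uX)=\eps^2w(X)$ and $w(XY)\le\eps\,w(X)w(Y)$.
\item If $u^i$ divides $X$, where $i\ge1$, then each of $b$ even shares of $X$ has weight at most $b^{-1/2}w(X)+2\eps^{2i-1}$.
\item If $w(X),w(Y)\le N$, then $|c|\le4N^4\le k/4$ and $w(E)\le2N^3$.
\end{enumerate}
\end{lemma}
\begin{proof}
Items 1 and 2 follow term by term from $\sqrt{s+t}\le\sqrt s+\sqrt t$. For item 3, use $|c|^{1/2}\eps+\eps^2w(E)=w(Y-X)\le2N$.
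\end{proof}

\section{Trees with prescribed Green function}
The following theorem involves no algebraic numbers. What matters is that $N$, and hence the degree bound, is independent of $h$.

\begin{theorem}\label{t:green}
If $N$ is sufficiently large, then every pair $(X,Y)$ with $w(X)\le N$ and $w(Y)\le1$ is $h$-good for every $h\ge0$.
\end{theorem}

Cutting into even shares at every height would let rounding errors pile up. Instead we send different monomials into different branches. A monomial of degree $j$ is then carried down to height $2j$, where truncation removes it.

\begin{proof}
Call $(X,Y)$ \emph{small} if $w(X)\le N$ and either $w(Y)\le1$, or $Y$ is a monomial with $w(Y)\le4$. We prove by induction on $m$ that all small pairs are $m$-good. Let $m\ge1$, and call a pair \emph{safe} if it is $h$-good for all $h<m$. By the induction hypothesis, small pairs are safe.

Fix $j\ge1$. A label is \emph{tame} if its degree is at most $2j$, its term of degree $j$ has weight $O(1)$, and its other terms have total weight $O(\eps)$. In this proof the implied constants do not depend on $N$, $j$, $h$ or $m$. Each claim below holds for any choice of the constants in its hypotheses, once $N$ is large in terms of them. Only finitely many choices are used, so one $N$ serves for the whole induction. Lemma \ref{l:weight}(3) applies to all tame or small pairs, so the condition $1\le k+c\le2k$ always holds.

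\begin{claim}\label{c:low}
If $X,Y$ are tame, $h<m$ and $h\le2j+2$, then $(X,Y)$ is $h$-good.
\end{claim}
If $h<2j$, truncation removes the term of degree $j$ from $Y$ and leaves a small pair. Otherwise truncate, and cut $kY+E$ into $k+c$ even shares. These are tame, as one sees by applying Lemma \ref{l:weight} separately to the term of degree $j$ and to the other terms. So Lemma \ref{l:split} reduces the claim to tame pairs at height $h-1$. At most three such steps are needed.

\begin{claim}\label{c:coast}
If $X,Y$ are tame, $h<m$ and $X\equiv Y\pmod{u^{\lfloor h/2\rfloor}}$, then $(X,Y)$ is $h$-good.
\end{claim}
As long as $h\ge4j+2$ we have $X=Y$, and Lemma \ref{l:split} with $k$ copies of $Y$ lowers the height without changing the pair. By Claim \ref{c:low} we may therefore assume $2j+3\le h\le4j+1$. Truncate the pair, and let $M_0$ be the term of degree $j$ of $Y$. We follow the quantity
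$$\Phi(X,Y)=w(Y-M_0)+w(Y-X).$$
It is $O(\eps)$ at the start, because $\lfloor h/2\rfloor>j$.

We lower the height $t$ from $h$ to $2j+2$, keeping the pair truncated and $Y-X$ divisible by $u^{t-2j-1}$. This holds for $t=h$, since $h-2j-1\le\lfloor h/2\rfloor$. Let $t\ge2j+3$ and $i=t-2j-2$. Then $c=0$ and $u^i$ divides $E$. Cut $E$ into $k$ even shares. Each share $e$ satisfies
$$w(e)\le\eps^3w(Y-X)+2\eps^{2i-1}.$$
Lemma \ref{l:split} replaces $(X,Y)$ by the pairs $(Y,Y+e)$. Truncated at height $t-1$, they become $(Y,Y-v+e)$, where $v$ is the term of degree $t/2$ of $Y$ (zero if $t$ is odd). Since $t/2\ge i$, the divisibility persists. Since $t/2>j$,
\begin{align*}
\Phi(Y,Y-v+e)&\le\bigl(w(Y-M_0)-w(v)+w(e)\bigr)+\bigl(w(v)+w(e)\bigr)\\
&\le\Phi(X,Y)+4\eps^{2i-1}.
\end{align*}
Each value of $i\ge1$ occurs at most once, so $\Phi=O(\eps)$ throughout. The pairs reached at height $2j+2$ are thus tame, and Claim \ref{c:low} applies.

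\medskip
The next claim lets us ignore the height.
\begin{claim}\label{c:free}
Let $X,Y$ be tame and $kY+E=Y_1+\dots+Y_{k+c}$. Suppose that at least $k/2$ of the labels $Y_i$ equal $Y$, and that $(Y,Y_i)$ is safe whenever $Y_i\ne Y$. Then $(X,Y)$ is safe.
\end{claim}
By Claim \ref{c:low} we need only consider $2j+3\le h<m$. Then the term $z$ of Lemma \ref{l:split} is a label of degree at most $2j$ and weight $O(N^2)$. Distribute $-z$ in even shares among the copies of $Y$. Each copy becomes a tame label congruent to $Y$ modulo $u^{\lfloor(h-1)/2\rfloor}$. Now use Claim \ref{c:coast} and Lemma \ref{l:split}.

\begin{claim}\label{c:slide}
Let $X,Y$ be tame with $Y-X=a\,u^iR$. Here $a\ne0$ is an integer, $i\ge1$, and $R-1$ is a label, with $w(au^i)=O(1)$ and $w(R-1)=O(1)$. Consider all sequences of nonzero integers $a_i=a,a_{i-1},\dots,a_1$ in which $a_l$ is $2a_{l+1}/k$ rounded up or down. For each of them put
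$$\tau=\sum_{l=1}^{i-1}a_lu^l,\qquad Z=Y+\tau R.$$
Then $Z$ and $Z-a_1uR$ are tame, and the terms of $\tau$ of degree at least $2$ have total weight $O(\eps^3)$. If all the pairs $(Z-a_1uR,\,Z)$ are safe, then so is $(X,Y)$.
\end{claim}
As $k/2$ is an integer, $|a_l|\le\lceil|a|(2/k)^{i-l}\rceil$. Therefore
$$w(a_lu^l)\le(\sqrt2\,\eps^3)^{i-l}\,w(au^i)+\eps^{2l-1}.$$
This gives the stated bound, and also $w(\tau)=O(\eps)$. The same estimates apply to initial segments $a_i,\dots,a_l$ of nonzero terms. Since $\deg(u^iR)\le2j$, all the labels
$$Z_l=Y+(a_{i-1}u^{i-1}+\dots+a_lu^l)R$$
are tame, with the same constants. The pair $(Z_l-a_lu^lR,\,Z_l)$ is $(X,Y)$ for $l=i$. For $l\ge2$ it has $c=0$ and $E=a_lu^{l-1}R$. So $kZ_l+E$ is the sum of $k/2$ copies of $Z_l$ and $k/2$ labels $Z_l+a'u^{l-1}R$, with $a'$ a rounding of $2a_l/k$. Each of the latter is either $Z_l$ or of the form $Z_{l-1}$. Apply Claim \ref{c:free} for $l=2,\dots,i$ in turn.

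\begin{claim}\label{c:pos}
Let $X,Y$ be tame. Then $(X,Y)$ is safe if either
\begin{enumerate}
\item $c\ge1$ and $w(E)\le1$, or
\item $Y-X$ is a monomial with positive coefficient.
\end{enumerate}
\end{claim}
In the first case, write $kY+E$ as the sum of $k$ copies of $Y$, the label $E$, and $c-1$ zeros. The pairs $(Y,E)$ and $(Y,0)$ are small, so Claim \ref{c:free} applies. Claim \ref{c:slide} with $R=1$ reduces the second case to the first, with $c=a_1$ and $E=0$.

\medskip
A negative monomial leads to $c<0$, which leaves too few children for this argument. We correct it by a factor $R$, chosen so that only positive differences remain.
\begin{claim}\label{c:neg}
Let $M=au^j$ with $a>0$ and $w(M)\le4$, and let $R=1-2u-2M$. Then $(-M,\,-M-MR)$ is safe.
\end{claim}
The label $-M-MR=-2M+2uM+2M^2$ is tame by Lemma \ref{l:weight}(1). Apply Claim \ref{c:slide} with $i=j$ and $-a$ in place of $a$. We have $a\le16N^{4j-2}$, which is at most $(k/2)^{j-1}$ if $j\ge2$. So it suffices to treat the tame pairs
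$$(Z+buR,\ Z),\qquad Z=-2M+2uM+2M^2-(\beta u+\tau')R,$$
where $u^2$ divides $\tau'$, $w(\tau')=O(\eps^3)$ and $\deg(\tau'R)\le2j$. Here $b=a\le16N^2$ and $\beta=\tau'=0$ if $j=1$, while $b=\beta=1$ if $j\ge2$.

Such a pair has $c=-b$ and $E=b(2u+2M)$. Expanding $\beta uR$, we find that $Z+2u+2M=D_1+D_2+D_3$, where
$$D_1=(2+2\beta)uM,\qquad D_2=2M^2,\qquad D_3=(2-\beta)u+2\beta u^2-\tau'R.$$
Hence
$$kZ+E=(k-4b)Z+b(Z+D_1)+b(Z+D_2)+b(Z+D_3).$$
This is a sum of $k-b$ labels, at least $k/2$ of which equal $Z$. Each $D_l$ has degree at most $2j$ and weight $O(\eps)$, so $Z+D_l$ is tame. The pairs $(Z,Z+D_1)$ and $(Z,Z+D_2)$ are safe by Claim \ref{c:pos}(2). The pair $(Z,Z+D_3)$ has $c=2-\beta\ge1$ and $E=2\beta u-\tau'R/u$, of weight $O(\eps)$. It is safe by Claim \ref{c:pos}(1). Claim \ref{c:free} finishes the proof of Claim \ref{c:neg}.

\medskip
We can now do the induction step. Let $(X,Y)$ be small, and truncate it at height $m$. It remains small, and $z=0$. In each case below we choose $k/2$ labels $Y_i$ for which $(Y,Y_i)$ is safe, and whose sum is $kY+kD$ with $w(D)=O(\eps)$. We then cut $E-kD$ into $k/2+c\ge k/4$ even shares. Each share $e$ has
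$$w(e)\le2N^{-5}\bigl(2N^3+N^5w(D)\bigr)+2\eps=O(\eps).$$
So $(Y,e)$ is small, and Lemma \ref{l:split} shows that $(X,Y)$ is $m$-good.

\begin{case} $w(Y)\le1$.
\end{case}
Make each term of $Y$ of weight above $1/8$ a group of its own. Collect the other terms greedily into groups of weight in $(1/8,1/4]$, leaving at most one lighter group. There are at most eight groups; add zeros to make exactly eight. For each group $Y'$ take $k/16$ copies of $16Y'$. This label has weight at most $1$ or is a monomial of weight at most $4$, so $(Y,16Y')$ is small. Here $D=0$.

\begin{case} $Y=M=au^j$ with $a>0$.
\end{case}
Take $k/2$ copies of $2M$. The pair $(M,2M)$ is safe by Claim \ref{c:pos}(2), and $D=0$.

\begin{case} $Y=-M=-au^j$ with $a>0$.
\end{case}
Take $k/2$ copies of $-2M+2uM+2M^2$ and use Claim \ref{c:neg}. Here $D=uM+M^2$ has weight $O(\eps)$.
\end{proof}

\section{The spectral radii and eigenvalues of trees}
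Fix $N$ as in Theorem \ref{t:green}, and put $\lambda_0=10\sqrt k$.

\begin{theorem}\label{t:main}
Let $\Lambda$ be a finite set of nonzero totally real algebraic integers, closed under conjugation, and suppose that $\lambda=\max_{\theta\in\Lambda}|\theta|\ge\lambda_0$. Then there is a tree with spectral radius $\lambda$ and maximum degree $\lfloor\lambda^2/4\rfloor+2$ that has every element of $\Lambda$ as an eigenvalue. No tree with spectral radius $\lambda$ has smaller maximum degree.
\end{theorem}

\begin{theorem}\label{t:radius}
For $\lambda\ge\lambda_0$ the following are equivalent.
\begin{enumerate}
\item $\lambda$ is the spectral radius of a graph.
\item $\lambda$ is the spectral radius of a tree.
\item $\lambda$ is a totally real algebraic integer with all conjugates in $[-\lambda,\lambda]$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:degree}
Let $\Delta$ be an integer with $2\sqrt{\Delta-1}>\lambda_0$. The following are equivalent.
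\begin{enumerate}
\item $\theta$ is an eigenvalue of a tree of maximum degree at most $\Delta$.
\item $\theta$ is a root of the matching polynomial of a graph of maximum degree at most $\Delta$.
\item $\theta$ is a totally real algebraic integer with all conjugates in the interval $(-2\sqrt{\Delta-1},2\sqrt{\Delta-1})$.
\end{enumerate}
\end{theorem}

Let $\Lambda$ be as in Theorem \ref{t:main}, and let $\mu=\mu_1>\mu_2>\dots>\mu_d>0$ be the distinct squares of its elements. They are the roots of a monic integer polynomial, and $\mu=\lambda^2\ge100k$. Put $q=\lfloor\mu/4\rfloor+1$.

We identify a polynomial in $y$ with the vector of its values at $\mu_1,\dots,\mu_d$. Let $\cL$ and $\cA$ be the images of $\Z[y]$ and $\Q[y]$ in $\R^d$. Then $\cL$ is a full lattice and $\cA$ is a dense subring. An element of $\cA$ with no zero coordinate is invertible in $\cA$.

\begin{definition}
A vector $t\in\cA$ is \emph{attained} if there is a rooted tree $T$, with at most $q$ children at each vertex and with $\rho(T-o)^2<\mu$, such that $f_T(\mu_\sigma)=t_\sigma$ for all $\sigma$. A product $B=B_1\times\dots\times B_d$ of nonempty open subsets of $\R$ is \emph{solid} if every point of $B\cap\cA$ is attained.
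\end{definition}

We first find one solid set, and then enlarge it. Let $P_n(y)=U_{2n+1}(x)/x$ and $Q_n(y)=U_{2n}(x)$. These are monic integer polynomials of degree $n$, with
\begin{equation}\label{e:PQ}
Q_{n+1}=yP_n-kQ_n,\qquad P_{n+1}=(y-k)P_n-kQ_n.
\end{equation}
This linear map has trace $y-2k$ and determinant $k^2$. So both sequences satisfy
\begin{equation}\label{e:V}
yV_n=V_{n+1}+2kV_n+k^2V_{n-1}\qquad(n\ge1).
\end{equation}
Put $L_\sigma(n)=|P_n(\mu_\sigma)|+|Q_n(\mu_\sigma)|$. The identity $yP_n^2-yP_nQ_n+kQ_n^2=k^{2n+1}$ shows that $L_\sigma(n)\to\infty$. From now on, implied constants may depend on $\Lambda$. By \eqref{e:PQ}, for $V=P$ and for $V=Q$,
\begin{equation}\label{e:size}
L_\sigma(n)\asymp L_\sigma(n+1)\asymp|V_n(\mu_\sigma)|+|V_{n+1}(\mu_\sigma)|.
\end{equation}

\begin{lemma}\label{l:digits}
There is a constant $C$ with the following property. Let $V=P$ or $V=Q$, let $n\ge d$, and let $e\in\cL$ satisfy $|e_\sigma|\le L_\sigma(n)$ for all $\sigma$. Then $e=\sum_{i=0}^{n+d}a_iV_i$ in $\cL$, with integers $|a_i|\le C$.
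\end{lemma}
\begin{proof}
Suppose that $l\ge d$, $e\in\cL$ and $|e_\sigma|\le AL_\sigma(l)$ for all $\sigma$. By \eqref{e:size} and interpolation, $e=g_0V_l+g_1V_{l+1}$ in $\R^d$, where $g_0,g_1$ are real polynomials of degree less than $d$ with coefficients $O(A)$. By \eqref{e:V}, $e$ is then a real combination of $V_{l-d+1},\dots,V_{l+d}$ with coefficients $O(A)$. Round these to integers. By \eqref{e:size}, the remainder $e'\in\cL$ satisfies $|e'_\sigma|\le A_0L_\sigma(l-1)$, where $A_0\ge1$ is independent of $A$ and $l$.

Do this with $A=A_0$ for $l=n,n-1,\dots,d$. Each $V_i$ is used at most $2d$ times. The last remainder lies in a fixed finite subset of $\cL$, and $V_0,\dots,V_{d-1}$ is a basis of $\cL$.
\end{proof}

\begin{lemma}\label{l:seed}
Define $\omega\in\R^d$ by
$$\omega_\sigma=\begin{cases}1&\text{if }\mu_\sigma<4k,\\ \frac12\bigl(1-\sqrt{1-4k/\mu_\sigma}\bigr)&\text{if }\mu_\sigma\ge4k.\end{cases}$$
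Every sufficiently small open box $W$ around $\omega$ is solid.
\end{lemma}
\begin{proof}
Choose $J\ge1$ with $2C^{1/2}\eps^{2J-1}\le1$. By \eqref{e:size} there is $\eta>0$ with $L_\sigma(n-J-d)\ge\eta L_\sigma(n)$ for all $\sigma$ and all $n\ge J+2d$. For such $n$, suppose that $p,p'\in\cL$ satisfy
\begin{equation}\label{e:near}
|p_\sigma-P_n(\mu_\sigma)|\le\eta L_\sigma(n),\qquad|p'_\sigma-Q_n(\mu_\sigma)|\le\eta L_\sigma(n)\qquad\text{for all }\sigma.
\end{equation}
Apply Lemma \ref{l:digits} with $n-J-d$ in place of $n$. We get labels $X,Y$, divisible by $u^J$ and with coefficients at most $C$ in absolute value, such that $p=\langle1+X\rangle_{2n+1}/x$ and $p'=\langle1+Y\rangle_{2n}$ in $\cL$. Both have weight at most $1$, so Theorem \ref{t:green} gives a tree $T$. If $p'$ has no zero coordinate, then $f_T(\mu_\sigma)=1-p_\sigma/p'_\sigma$ for all $\sigma$. Since $2k\le q$ and $\rho(T)^2<8k<\mu$, the vector $1-p/p'$ is attained.

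Next, there is a sequence of $n\to\infty$ along which $P_n(\mu_\sigma)/Q_n(\mu_\sigma)\to1-\omega_\sigma$ for all $\sigma$. Indeed, for $x\ge2\sqrt k$ we have $U_{n+1}/U_n\to(x+\sqrt{x^2-4k})/2$. For $x=2\sqrt k\cos\vartheta$ with $0<\vartheta<\pi/2$ we have
$$\frac{U_{2n+1}}{U_{2n}}=\sqrt k\,\frac{\sin(2n+2)\vartheta}{\sin(2n+1)\vartheta}.$$
By Dirichlet's approximation theorem, we can make $(2n+2)\vartheta\to0$ modulo $2\pi$ for all the finitely many angles involved. Along this sequence $|Q_n(\mu_\sigma)|\to\infty$.

Now let $t\in\cA$ with $|t_\sigma-\omega_\sigma|\le\eta/2$ for all $\sigma$. Choose a positive integer $D$ with $Dt\in\cL$. Take $p'\in D\cL$ at distance $O(D)$ from $Q_n$, and put $p=(1-t)p'\in\cL$. For large $n$ in our sequence, \eqref{e:near} holds and $p'$ has no zero coordinate. So $t$ is attained.
\end{proof}

Since $0<\omega_1\le2k/\mu\le1/50$, we always take $W_1\subset(0,1/16)$. Put
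$$\psi_{j,\sigma}(s)=\frac{j}{\mu_\sigma(1-s)},\qquad\psi_j(B)=\prod_{\sigma=1}^d\psi_{j,\sigma}\bigl(B_\sigma\setminus\{1\}\bigr).$$

\begin{lemma}\label{l:ops}
Let $B$ and $B'$ be solid.
\begin{enumerate}
\item If $B_1+B'_1\subset(0,1/4)$, then $B+B'$ is solid.
\item If $B_1\subset(0,1)$ and $1\le j\le q$, then $\psi_j(B)$ is solid.
\end{enumerate}
\end{lemma}
\begin{proof}
By density, a point of $(B+B')\cap\cA$ is the sum of a point of $B\cap\cA$ and a point of $B'\cap\cA$. Identify the roots of the two trees. By \eqref{e:f} the functions $f_T$ add, and by Lemma \ref{l:basic}(2) the new root has at most $\mu/4$ children.

If $t\in\psi_j(B)\cap\cA$, then $1-j/(yt)\in B\cap\cA$. Its tree has $\rho^2<\mu$ by Lemma \ref{l:basic}(2). Join a new root to the roots of $j$ copies of it.
\end{proof}

A subset of $\R$ is \emph{cofinite} if its complement is finite. The maps $\psi_{j,\sigma}$ preserve this property, and the sum of a cofinite set and a nonempty open set is $\R$.

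\begin{lemma}\label{l:tune}
Suppose that $\mu_\sigma\ge4k$. Let $B$ be solid with $B_1,B_\sigma\subset(0,1/16)$, and assume $\sup B_1\le\inf B_\sigma$ if $\sigma\ne1$. For every $a\in[1/8,1)$ there is a solid set $B'$ with $a\in B'_\sigma$ such that:
\begin{enumerate}
\item if $\sigma\ne1$, then $B'_1\subset(0,a]$;
\item if $\sigma=1$ and $B_2,\dots,B_d$ are cofinite, then so are $B'_2,\dots,B'_d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\nu=\mu_\sigma$. For $t\in[1/16,1)$ put
$$j(t)=\min\{q,\lfloor7\nu t/8\rfloor\},\qquad t^*=1-\frac{j(t)}{\nu t}.$$
Then $j(t)\ge1$, $t^*\in[1/8,1)$ and $\psi_{j(t),\sigma}(t^*)=t$. If $j(t)=q$, then
$$t-t^*=\frac{q/\nu-t(1-t)}{t}\ge\frac q\nu-\frac14>0.$$
Otherwise $t^*\le1/8+16/\nu\le1/7$. So finitely many steps $t\mapsto t^*$ lead from $a$ to some $a'\in[1/8,1/7]$.

Pick $s\in B_\sigma$, and put $t_0=a'-s\in[1/16,1/7]$ and $t_{n+1}=t_n^*$. By induction $t_n\le1/7$ and $j(t_n)\le\nu/8$. For $j\le\nu/8$, the maps $\psi_{j,\sigma}$ and $\psi_{j,1}$ send $(0,1/6)$ into itself with derivative less than $1/2$. Hence
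$$B^{(n)}=\psi_{j(t_0)}\circ\dots\circ\psi_{j(t_{n-1})}(B)$$
is solid, its first factor lies in $(0,1/6)$, and its $\sigma$-th factor lies within $2^{-n}$ of $t_0$. So $B+B^{(n)}$ is solid, and for large $n$ its $\sigma$-th factor contains $s+t_0=a'$.

Shrink this factor to a short interval around $a'$, and apply the maps $\psi_j$ that lead from $a'$ back to $a$. Call the result $B'$. The $\sigma$-th factors stay in $(0,1)$. If $\sigma\ne1$, then, as $\mu>\nu$, each operation preserves the property that the first factor lies to the left of the $\sigma$-th. So the first factors stay in $(0,1)$ too, $B'$ is solid, and item 1 holds. For $\sigma=1$, each operation preserves cofiniteness of the other factors.
\end{proof}

\begin{lemma}\label{l:line}
For each $\sigma\ne1$ there is a solid set $S^\sigma$ whose $\sigma$-th factor is $\R$ and whose first factor lies in $(0,4/\mu)$.
\end{lemma}
\begin{proof}
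It is enough to find a solid $B$ with $1\in B_\sigma$ and $B_1\subset(0,1/2)$. For then the $\sigma$-th factor of $\psi_1(B)$ contains all reals of large absolute value, and we can take $S^\sigma=\psi_1(B)+\psi_1(B)$.

If $\mu_\sigma<4k$, take $B=W$. Otherwise $\omega_1<\omega_\sigma\le1/2$, and so $\psi_{1,1}(\omega_1)<\psi_{1,\sigma}(\omega_\sigma)<1/16$. Thus $\psi_1(W)$ satisfies the hypotheses of Lemma \ref{l:tune} when $W$ is small.

Let $\beta(\nu)=\frac12(1+\sqrt{1-4/\nu})$, and fix $\gamma$ with $\beta(\mu_\sigma)<\gamma<\beta(\mu)$. The sequence $a_0=1$, $a_{n+1}=1-1/(\mu_\sigma a_n)$ decreases to $\beta(\mu_\sigma)$. The iterates $\psi_{1,1}^n(\gamma)$ decrease to $1-\beta(\mu)<1/2$. Choose $n$ with $a_n<\gamma$ and $\psi_{1,1}^n(\gamma)<1/2$. Lemma \ref{l:tune} gives a solid $B'$ with $a_n\in B'_\sigma$ and $B'_1\subset(0,\gamma)$. Then $B=\psi_1^n(B')$ is as required.
\end{proof}

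\begin{proof}[Proof of Theorem \ref{t:main}]
Put $B^1=W$ and $B^\sigma=\psi_1(B^{\sigma-1}+S^\sigma)$ for $\sigma=2,\dots,d$. By induction and Lemma \ref{l:ops}, $B^\sigma$ is solid, its first factor lies in $(0,1/16)$, and its factors $2,\dots,\sigma$ are cofinite.

Pick $s$ in the first factor of $\psi_1(W)$, so that $0<s<2/\mu$. Apply Lemma \ref{l:tune} to $B^d$ with $\sigma=1$ and $a=1-s$. We get a solid $B'$ with $1-s\in B'_1$ and all other factors cofinite. Hence $(1,\dots,1)\in B'+\psi_1(W)$. By density there are $t\in B'\cap\cA$ and $t'\in W\cap\cA$ with
$$t_\sigma+\psi_{1,\sigma}(t'_\sigma)=1\qquad\text{for all }\sigma.$$
Take trees attaining $t$ and $t'$, and make the root of the second a new child of the root of the first. The resulting tree $T$ has maximum degree at most $q+1$. It satisfies $\rho(T-o)^2<\mu$, and $f_T(\mu_\sigma)=1$ for all $\sigma$. By Lemma \ref{l:basic}, $\rho(T)=\lambda$ and all the numbers $\pm\sqrt{\mu_\sigma}$ are eigenvalues of $T$.

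Finally, a tree with spectral radius $\lambda$ and maximum degree $\Delta$ has $\Delta-1>\lambda^2/4$. Hence $\Delta\ge q+1=\lfloor\lambda^2/4\rfloor+2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:radius} and Theorem \ref{t:degree}]
In Theorem \ref{t:radius}, item 2 implies item 1, and item 1 implies item 3 as noted in the introduction. Given item 3, apply Theorem \ref{t:main} to the set of conjugates of $\lambda$.

We turn to Theorem \ref{t:degree}. The matching polynomial of a tree is its characteristic polynomial. The matching polynomial of a connected graph divides the characteristic polynomial of its path tree, whose maximum degree is no larger \cite{godsil}. So items 1 and 2 are equivalent. They imply item 3 by Lemma \ref{l:basic}(3).

Assume item 3. The number $0$ is an eigenvalue of a single vertex, so let $\theta\ne0$. For $n\ge3$ the number $\lambda=2\sqrt{\Delta-1}\cos(\pi/n)$ is dominant. For large $n$ it exceeds $\lambda_0$ and the absolute values of all conjugates of $\theta$. Apply Theorem \ref{t:main} to the conjugates of $\theta$ and $\lambda$. As $\lambda^2/4<\Delta-1$, the resulting tree has maximum degree at most $\Delta$.
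\end{proof}

\begin{remark}
Consider bond percolation on the $\Delta$-regular tree, with any parameter in $(0,1)$. By \cite[Theorem 2]{salez2}, every atom of its expected spectral measure is an eigenvalue of a finite subtree. Conversely, every finite rooted tree of maximum degree at most $\Delta$ is the cluster of the root with positive probability. So for $2\sqrt{\Delta-1}>\lambda_0$ the atoms are exactly the numbers in item 3 of Theorem \ref{t:degree}.
\end{remark}

\section{General $r$-uniform hypergraphs}
Following \cite{LM}, the spectral radius $\rho(H)$ of an $r$-uniform hypergraph $H$ is the maximum of $r!\sum_{e\in E(H)}\prod_{v\in e}x_v$ over $\|\mathbf x\|_r=1$. A hypertree is \emph{$\alpha$-normal} if its vertex--edge incidences carry positive weights with sum $1$ at every vertex and product $\alpha$ on every edge. By \cite[Lemma 3]{LM}, this happens if and only if $\rho(H)=(r-1)!\,\alpha^{-1/r}$.

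\begin{theorem}\label{t:hyper}
Let $r\ge2$, and let $\mu\ge\lambda_0^2$ be an algebraic number whose conjugates are all positive. The following are equivalent.
\begin{enumerate}
\item $(r-1)!\sqrt[r]{\mu}$ is the spectral radius of a connected $r$-uniform hypergraph.
\item $(r-1)!\sqrt[r]{\mu}$ is the spectral radius of an $r$-uniform hypertree.
\item $\mu$ is an algebraic integer and is the largest of its conjugates.
\end{enumerate}
\end{theorem}
\begin{proof}
Item 2 implies item 1. Assume item 1. The eigenvalues of the adjacency hypermatrix are the roots of a monic integer polynomial, and $\sqrt[r]\mu$ is an eigenvalue of largest modulus \cite{CD}. Every conjugate of $\mu$ is the $r$-th power of one of these roots, and item 3 follows.

Assume item 3. Then $\sqrt\mu$ is dominant, so by Theorem \ref{t:radius} it is the spectral radius of a tree. This tree is $(1/\mu)$-normal. Add $r-2$ new vertices to each edge, each with weight $1$, as in \cite[Section 4]{LM}. The result is a $(1/\mu)$-normal $r$-uniform hypertree.
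\end{proof}

\begin{remark}
For $r\ge3$, hypertrees also give values of $\mu$ with non-real conjugates, and Theorem \ref{t:hyper} does not describe these. For example, a $3$-uniform edge with one pendant edge at each vertex has $(\mu-1)^3=\mu^2$, a cubic equation of discriminant $-31$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{CD} J. Cooper and A. Dutle, Spectra of uniform hypergraphs, \emph{Linear Algebra Appl.} 436 (2012), 3268--3292.
\bibitem{dong} F. Dong, Spectral radii of connected graphs with prescribed maximum degree, arXiv:2611.28588.
\bibitem{estes} D. R. Estes, Eigenvalues of symmetric integer matrices, \emph{J. Number Theory} 42 (1992), 292--296.
\bibitem{godsil} C. D. Godsil, Matchings and walks in graphs, \emph{J. Graph Theory} 5 (1981), 285--297.
\bibitem{HL} O. J. Heilmann and E. H. Lieb, Theory of monomer-dimer systems, \emph{Comm. Math. Phys.} 25 (1972), 190--232.
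\bibitem{hoffman} A. J. Hoffman, On limit points of spectral radii of non-negative symmetric integral matrices, in \emph{Graph Theory and Applications}, Lecture Notes in Math. 303, Springer, 1972, 165--172.
\bibitem{JTYZZ} Z. Jiang, J. Tidor, Y. Yao, S. Zhang and Y. Zhao, Equiangular lines with a fixed angle, \emph{Ann. of Math.} 194 (2021), 729--743.
\bibitem{lind} D. Lind, The entropies of topological Markov shifts and a related class of algebraic integers, \emph{Ergodic Theory Dynam. Systems} 4 (1984), 283--300.
\bibitem{LM} L. Lu and S. Man, Connected hypergraphs with small spectral radius, arXiv:1402.5402.
\bibitem{robinson} R. M. Robinson, Intervals containing infinitely many sets of conjugate algebraic integers, in \emph{Studies in Mathematical Analysis and Related Topics}, Stanford Univ. Press, 1962, 305--315.
\bibitem{salez} J. Salez, Every totally real algebraic integer is a tree eigenvalue, \emph{J. Combin. Theory Ser. B} 111 (2015), 249--256.
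\bibitem{salez2} J. Salez, Spectral atoms of unimodular random trees, \emph{J. Eur. Math. Soc.} 22 (2020), 345--363; arXiv:1609.09374.
\bibitem{schildkraut} C. Schildkraut, Equiangular lines and large multiplicity of fixed second eigenvalue, arXiv:2302.12230.
\bibitem{shearer} J. B. Shearer, On the distribution of the maximum eigenvalue of graphs, \emph{Linear Algebra Appl.} 114/115 (1989), 17--20.
\bibitem{smith} J. H. Smith, Some properties of the spectrum of a graph, in \emph{Combinatorial Structures and their Applications}, Gordon and Breach, 1970, 403--406.
\end{thebibliography}

\end{document}
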